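# The Weinstein–Moser theorem for Morse–Bott minima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a Hamiltonian have a Morse–Bott minimum along a closed symplectic submanifold $M$ of codimension $2k$. We prove that every sufficiently low energy level carries at least $\operatorname{CL}(M)+k$ periodic orbits of uniformly bounded period, where $\operatorname{CL}$ is the cup-length. If the orbits are nondegenerate, there are at least $k\dim H^*(M;\mathbb Q)$. No resonance condition is imposed, and both bounds are sharp. The theorem extends to every Morse–Bott minimum that is not coisotropic, and hence to every nonzero magnetic field on a closed manifold. For a generic Hessian along a symplectic minimum with $k\ge2$ and $\dim M>0$, the number of periodic orbits tends to infinity as the energy tends to its minimum.

## 1. Introduction

The theorem of Weinstein [W] and Moser [Mo] gives $k$ periodic orbits on every energy level near a nondegenerate minimum with $k$ degrees of freedom. What remains of it when the equilibrium is not isolated? Lerman and Tokieda [LT], and then Ginzburg and Lerman [GL], treated the degeneracy caused by a symmetry group. For a general manifold of equilibria the question is the generalized Weinstein–Moser problem [Ke, Gi2]. It contains Arnold's problem on the periodic motions of a slow charge in a magnetic field [Ar].

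### Setting

Let $(P,\omega)$ be a symplectic manifold and $H:P\to[0,\infty)$ a smooth function. Assume that $M=H^{-1}(0)$ is a closed submanifold and that the Hessian of $H$ is positive definite in the normal directions. We replace $P$ by a small neighbourhood of $M$ and define $X_H$ by $\omega(X_H,\cdot)=dH$.

The nonzero eigenvalues of the linearization of $X_H$ at $x\in M$ are $\pm\mathrm i\lambda_j(x)$, where
$$\lambda_1(x)\ge\dots\ge\lambda_{k(x)}(x)>0,\qquad 2k(x)=\operatorname{rank}\omega|_{(T_xM)^\omega}.$$
Put
$$M_+=\{x:k(x)>0\},\qquad k=\min_{x\in M_+}k(x),\qquad \tau(x)=\sum_j\lambda_j(x).$$
We assume that the open set $M_+$ is nonempty, that is, $M$ is not coisotropic. If $M$ is symplectic, then $M_+=M$ and $2k=\operatorname{codim}M$.

Let $\mathcal P(e,T)$ be the number of geometrically distinct periodic orbits on $\{H=e\}$ of minimal period at most $T$. Let $\operatorname{CL}$ be the maximal length of a nonzero product of rational cohomology classes of positive degree, and $\operatorname{SB}$ the sum of the rational Betti numbers.

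### Previous results

*Existence.* For symplectic $M$, Ginzburg and Gürel [GG] found one periodic orbit on every low level under topological hypotheses, which Usher [U] removed. For magnetic flows, Assenza [As] found one orbit when the field vanishes nowhere. Assenza, Benedetti and Macarini [ABM] recently extended this to every nonzero field and localized the orbit.

*Multiplicity.* Arnold [Ar] and Ginzburg [Gi1] treated nonvanishing magnetic fields on surfaces. For symplectic $M$, Kerman [Ke] obtained $q\operatorname{CL}(M)+k$ orbits under a global resonance condition: each relation $\lambda_i=n\lambda_j$ must hold everywhere or nowhere on $M$. Here $q\ge1$ is the number of resonance classes. He suggested that the true bound is $k(\operatorname{CL}(M)+1)$. Ginzburg and Kerman [GK1] obtained $\operatorname{SB}(M)$ orbits in the nondegenerate case when $\lambda_1=\dots=\lambda_k$ at every point. See [BBS] for a recent account.

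Without such conditions, the periodic orbits of the linearized flow need not form a manifold or an orbifold. To my knowledge, no general lower bound greater than one was known.

### New results

**Theorem A.** *There are $e_*,T_*>0$ such that*
$$\mathcal P(e,T_*)\ge \operatorname{CL}(M_+)+k\qquad\text{for every }0<e<e_*.$$

A periodic orbit is *nondegenerate* if $1$ is not an eigenvalue of its linearized return map within the energy level.

**Theorem B.**

(a) *For every integer $\beta\le\operatorname{SB}(M_+)$ there are $e_*,T_*>0$ with the following property. If $0<e<e_*$ and all orbits of period at most $T_*$ on $\{H=e\}$, iterates included, are nondegenerate, then $\mathcal P(e,T_*)\ge k\beta$.*

(b) *Suppose that $k(x)$ is constant, so that $\tau$ is smooth, and that $\tau$ has finitely many critical points. Then the bound in Theorem A improves to $k(\operatorname{CL}(M)+1)$.*

**Theorem C.** *Suppose that $\tau$ attains its maximum at $x_0$, and that $x_0$ is not a local maximum of $\lambda_j$ for some $j\le k(x_0)$. Then for every $N$ there are $e_*,T_*>0$ such that $\mathcal P(e,T_*)\ge N$ for every $0<e<e_*$.*

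Theorem B(b) proves Kerman's suggested bound under a generic condition on the Hessian alone. Section 8 shows that Theorems A and B are sharp. In particular, Kerman's bound fails in general for orbits of bounded period. I do not know whether it holds when orbits of all periods are counted. Section 8 also shows that the hypothesis of Theorem C is generic when $M$ is symplectic, $\dim M>0$ and $k\ge2$.

For a magnetic flow, $P=T^*M$ carries the symplectic form twisted by a closed 2-form $\sigma$, and $H$ is the kinetic energy. The $\pm\mathrm i\lambda_j(x)$ are the nonzero eigenvalues of the Lorentz force, so $2k(x)=\operatorname{rank}\sigma_x$.

**Corollary.** *Let $\sigma\not\equiv0$ be a closed 2-form on a closed Riemannian manifold, and let $2k$ be its smallest nonzero rank. Every sufficiently low energy level $e$ carries at least $\operatorname{CL}(\{\sigma\ne0\})+k$ contractible periodic magnetic geodesics of length $O(\sqrt e)$.*

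For example, a symplectic magnetic field on $\mathbb T^{2m}$ with any metric has at least $3m$ such orbits, and at least $m4^m$ in the nondegenerate case. Applied to a smooth reduced space, the theorems count relative periodic orbits near a Morse–Bott family of relative equilibria.

### Method

Orbits of bounded period are detected by a finite-dimensional function close to a Rayleigh quotient (§2). The difficulty is to distinguish simple orbits from iterates.

We suppose that the number of orbits stays bounded along a sequence of levels (§4). Smith theory then bounds the cohomology contributed by certain prime iterates (§5). The Rayleigh quotient has extra symmetries, which convert this bound into a rigidity property of the frequencies (§6). Rigidity lets us compute the cohomology of a period window so narrow that each simple orbit appears in it at most once (§7).

The use of iterates follows Gromoll and Meyer [GM]. The choice of window is modelled on the common index jump of Long and Zhu [LZ]. Smith theory was applied to systems with finitely many periodic orbits by Shelukhin [Sh] and by Çineli, Ginzburg and Gürel [CGG].

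## 2. Reduction to finite dimensions

Let $Q$ be the Hessian of $H$ and $B$ the linearization of $X_H$, both on $TP|_M$. Then $\omega(Bz,z')=Q(z,z')$ and $\ker B=TM$. Fix a splitting $TP|_M=TM\oplus\mathcal N$. Give $\mathcal N$ the metric $Q$, and write $\bar z$ for the $\mathcal N$-component of $z$.

Since $Q(Bz,z')=\omega(Bz',Bz)$, the endomorphism $\bar B$ induced on $\mathcal N$ is skew-adjoint. Thus $A=-\mathrm i\bar B$ is Hermitian on $E=\mathcal N\otimes\mathbb C$, and its positive eigenvalues are the $\lambda_j$. Put $K=\operatorname{rank}E$ and $\|A\|=\max_x\|A_x\|$.

Let $S^1=\mathbb R/2\pi\mathbb Z$ act on $E^L=E\oplus\dots\oplus E$ with weight $l$ on the $l$-th summand. On the unit sphere bundle $S(E^L)$ define
$$f(x,v)=\sum_{l=1}^L\frac1l\langle A_xv_l,v_l\rangle .$$

**Lemma 1.** *Fix $b>0$ and $L>2b\|A\|$. For small $\varepsilon\ge0$ there are smooth $S^1$-invariant functions $F_\varepsilon$ on $\{f>1/(2b)\}$ that converge uniformly in $C^2$ to $F_0=1/f$. For $\varepsilon>0$ there is an equivariant injection $(x,v)\mapsto(\gamma,T)$ from the critical set of $F_\varepsilon$ to the set of solutions of*
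$$\dot\gamma=TX_H(\gamma),\qquad \gamma:S^1\to\{H=\varepsilon^2/2\}.\tag{1}$$
*The loop $\gamma$ lies within $O(\varepsilon)$ of $x$, and $T=F_\varepsilon(x,v)+O(\varepsilon)$. If the periodic orbit is nondegenerate, so is the critical circle.*

*Proof.* As in [GK2, §3], choose a smooth family of Darboux charts $\phi_x:(T_xP,0)\to(P,x)$, $x\in M$, with $d\phi_x(0)=\mathrm{id}$. Let $\Lambda_x$ be the space of Sobolev $H^1$ loops in $T_xP$ whose mean lies in $\mathcal N_x$. The map $(x,\zeta)\mapsto\phi_x\circ\zeta$ identifies a neighbourhood of the zero section of $\Lambda$ with a tubular neighbourhood of $M$ in $H^1(S^1,P)$.

The function $H_\varepsilon(x,z)=\varepsilon^{-2}H(\phi_x(\varepsilon z))$ extends smoothly to $\varepsilon=0$, with $H_0=\frac12|\bar z|^2$. All integrals below are averages over $S^1$. In the coordinates $\zeta=\varepsilon z$, the free-period action divided by $\varepsilon^2$ is
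$$\mathcal A_\varepsilon(x,z,T)=\tfrac12\int\omega_x(\dot z,z)-T\int\big(H_\varepsilon(x,z)-\tfrac12\big).$$
For $\varepsilon,T>0$, its critical points solve (1). They have nullity one when the orbit is nondegenerate.

Identify $v\in E_x^L$ isometrically with the loop $\sqrt2\operatorname{Re}\sum v_le^{\mathrm ilt}$ in $\mathcal N_x$. Let $\Pi$ be the $L^2$ projection onto such loops. For $\|v\|=1$ and $\rho>0$, set
$$\mathcal B_\varepsilon(x,v;z,T,\rho)=\mathcal A_\varepsilon(x,z,T)+\frac1{2T}\|\rho v-T\Pi\bar z\|^2 .$$
Then
$$\mathcal B_0=\tfrac12\int\omega_x(\dot z,z)-\frac T2\|\bar z-\Pi\bar z\|^2-\rho\langle v,\bar z\rangle+\frac{\rho^2}{2T}+\frac T2 .$$

For $0<T\le2b$, the part quadratic in $z$ is nondegenerate on each Fourier mode:

- On mode $0$ it is $-\frac T2Q|_{\mathcal N}$.
- On modes $1,\dots,L$ it is the symplectic area.
- On a mode $l>L$ it is represented by $\mathrm il-TB$, whose inverse exists and has norm $O(1/l)$.

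It therefore defines an isomorphism from $\Lambda_x$ to its $L^2$ completion.

The unique critical point in $z$ has modes $z_l=\rho Bv_l/(\mathrm il)$ for $1\le l\le L$, and no others. Thus $\bar z_l=\rho Av_l/l$, and the critical value is
$$-\frac{\rho^2}2f(x,v)+\frac{\rho^2}{2T}+\frac T2 .$$
As a function of $(T,\rho)$, this has the nondegenerate critical point $T=\rho=1/f$, with value $1/(2f)$.

Apply the implicit function theorem over the compact set $\{f\ge1/(2b)\}$. It continues this critical point in $(z,T,\rho)$ smoothly to small $\varepsilon$, and uniqueness makes the continuation equivariant. Let $F_\varepsilon(x,v)$ be twice its critical value.

A critical point of $F_\varepsilon$ gives a critical point of $\mathcal B_\varepsilon$ of the same nullity. Now $\mathcal B_\varepsilon$ is $\mathcal A_\varepsilon$ plus a definite quadratic form in the independent variable $\rho v-T\Pi\bar z$. Hence $\rho v=T\Pi\bar z$, and $(x,z,T)$ is a critical point of $\mathcal A_\varepsilon$, again of the same nullity. Finally, $(\gamma,T)$ determines $x$ and $z$, and therefore $v$. ∎

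## 3. Cohomology of the limit problem

We use Čech cohomology, with rational coefficients unless stated otherwise. For a circle action with finite stabilizers on a compact pair, equivariant cohomology is the cohomology of the quotient. It vanishes if and only if the ordinary cohomology of the pair vanishes.

Let $E_x^{\ge s}$ be the sum of the eigenspaces of $A_x$ with eigenvalue at least $s$. For $t\in(0,\infty)^r$ define the compact set
$$Z(t)=\{(x,v)\in S(E^r): v_j\in E_x^{\ge t_j}\text{ for all }j\}.$$
It lies over $M_+$. Inequalities between vectors are meant in every coordinate. If $t\le t'$, then $Z(t')\subset Z(t)$. Since $Z(t)=\bigcap_{s<t}Z(s)$, continuity of Čech cohomology gives
$$H^*(Z(t))=\varinjlim_{s<t}H^*(Z(s)).\tag{2}$$

For $T>0$ put $Z_T=Z(1/T,2/T,\dots,L/T)$. This is independent of $L>T\|A\|$. Its $\mathbb Z/p$-fixed set is a copy of $Z_{T/p}$.

Over each $x$, the set $\{f\ge1/T\}$ deformation retracts onto $Z_T$: shrink to zero the components of $v$ on which $\bigoplus_l A_x/l$ is less than $1/T$, and normalize. Comparing Leray spectral sequences over $M$ shows that
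$$Z_T\hookrightarrow\{f\ge1/T\}\tag{3}$$
is a cohomology isomorphism for all coefficients. The same holds on $\mathbb Z/p$-fixed sets.

For $0<a<b$ define the *window cohomology*
$$W(a,b)=H^*_{S^1}(Z_b,Z_a).$$
It is a graded module over $R=H^*(M_+)[u]$, where $u$ generates $H^2(BS^1)$.

**Lemma 2.** *Let $l^1,\dots,l^q\in\mathbb N^r$ have $qr$ distinct entries in total. If $H^*(Z(l^\alpha/b),Z(l^\alpha/a))\ne0$ for every $\alpha$, then $\dim W(a,b)\ge q$.*

*Proof.* Take $L$ larger than all the entries. Let a second circle act on the $l$-th summand of $E^L$ with weight $\alpha l$ if $l$ is an entry of $l^\alpha$, and trivially otherwise. It acts on $(Z_b/S^1,Z_a/S^1)$. The fixed pair is the disjoint union of the $q$ pairs
$$\big(Z(l^\alpha/b)/S^1,\ Z(l^\alpha/a)/S^1\big)$$
and one further pair, formed by the remaining summands. For a circle action on a compact finite-dimensional pair with finitely many orbit types, the total Betti number of the fixed pair is at most that of the pair [Br, III.10]. ∎

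For a graded $R$-module $Y$, let $\ell(Y)$ be the least $n\ge0$ with $(R^{>0})^nY=0$. If $Y'\to Y\to Y''$ is exact, then
$$\ell(Y)\le\ell(Y')+\ell(Y'').\tag{4}$$
For an interval $\Delta$ of degrees, let $Y^\Delta$ be the subquotient module formed by those degrees. The functor $Y\mapsto Y^\Delta$ is exact.

## 4. Sequences of levels with few orbits

Suppose that one of the theorems fails. Then there is a sequence $\varepsilon_\nu\to0$ such that $\mathcal P(\varepsilon_\nu^2/2,\nu)$ is less than the asserted bound. In the case of Theorem B(a), all orbits of period at most $\nu$ on the $\nu$-th level are also nondegenerate.

After passing to a subsequence, we obtain an integer $N\ge0$, less than the asserted bound, with the following property.

> **(S)** The level $\{H=\varepsilon_\nu^2/2\}$ has simple orbits $\gamma_{1,\nu},\dots,\gamma_{N,\nu}$. As $\nu\to\infty$, the orbit $\gamma_{i,\nu}$ shrinks to a point $x_i\in M$ and its period tends to $2\pi T_i\in(0,\infty)$. The infimum of the periods of all other simple orbits on the level tends to infinity.

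The orbits shrink because $X_H=O(\varepsilon_\nu)$ on the level. The $T_i$ are positive because a Lipschitz constant of a vector field bounds the periods of its nonconstant orbits from below [Y]. The points $x_i$ need not be distinct.

We assume (S) until the end of §7. Put
$$\Sigma=\{nT_i:n\ge1,\ 1\le i\le N\},\qquad \kappa=2K+\dim M.$$
Write $F_\nu=F_{\varepsilon_\nu}$. In every argument, the window and $L$ are fixed first and $\nu$ is then taken large.

**Lemma 3.** *Let $0<a<b$ lie outside $\Sigma$. For large $\nu$ there are regular values $a_\nu\to a$ and $b_\nu\to b$ of $F_\nu$ with the following properties.*

(i) *The inclusion $(Z_b,Z_a)\subset(\{F_\nu\le b_\nu\},\{F_\nu\le a_\nu\})$ is a cohomology isomorphism for all coefficients. The same holds equivariantly and on $\mathbb Z/p$-fixed sets.*

(ii) *The critical circles with values in $[a_\nu,b_\nu]$ correspond injectively to iterates $\gamma_{i,\nu}^n$ with $a<nT_i<b$. The circle corresponding to $\gamma_{i,\nu}^n$ has stabilizer $\mathbb Z/n$. Its local cohomology, ordinary or rational equivariant, lies in degrees within $\kappa$ of $2nT_i\tau(x_i)$.*

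(iii) *$\ell(W(a,b)^\Delta)$ is at most the number of these circles whose local equivariant cohomology is nonzero in some degree of $\Delta$.*

*Proof.* The correspondence and the stabilizers in (ii) follow from Lemma 1 and (S).

For (i), let $c\in\{a,b\}$. Choose a small $\eta>0$ such that $F_\nu$ has no critical value in $[c-\eta,c+\eta]$ for large $\nu$. Put $c_\nu=c+2\|F_\nu-F_0\|_{C^0}+1/\nu$. For $\nu'\gg\nu\gg0$,
$$\{F_\nu\le c-\eta\}\subset\{F_{\nu'}\le c_{\nu'}\}\subset\{F_\nu\le c_\nu\}\subset\{F_{\nu'}\le c+\eta\}.$$
Both composites of two consecutive inclusions are homotopy equivalences, so the middle inclusion is a cohomology isomorphism. A nested subsequence of the compact sets $\{F_\nu\le c_\nu\}$ has intersection $\{F_0\le c\}$. Continuity and (3) now give (i). The argument also applies to fixed sets, since a critical point of the restriction to a fixed set is a critical point of $F_\nu$.

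For the degrees in (ii), note that the critical points in question accumulate only at critical points $(x_i,v)$ of $F_0$ with value $T=nT_i$. At such a point, the Hessian of $F_0$ along the fibre is a positive multiple of
$$w\mapsto\sum_l\big\langle(1/T-A_{x_i}/l)w_l,w_l\big\rangle .\tag{5}$$
Its negative complex directions correspond to pairs $(j,l)$ with $l<T\lambda_j(x_i)$. Its null directions correspond to equality. Hence the full Hessian has index at least $2T\tau(x_i)-2K$, and index plus nullity at most $2T\tau(x_i)+\dim M$.

Both inequalities persist for large $\nu$. Local cohomology lies in degrees between the index and the index plus nullity [GM, Ch]. The Gysin sequence gives the same bounds for rational equivariant local cohomology.

For (iii), $R$ acts on the local equivariant cohomology of a circle $O$ through $H^*_{S^1}(O)=\mathbb Q$. Filter by sublevel sets and apply (4). ∎

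In particular, for $a,b\notin\Sigma$ the group $H^*(Z_b,Z_a;\mathbb Z)$ is finitely generated. It vanishes if $[a,b]$ misses $\Sigma$.

## 5. Prime iterates

The local cohomology of $\gamma_{i,\nu}$ may have unbounded dimension as $\nu\to\infty$. The Gromoll–Meyer bound for iterates therefore does not bound $W$. The following proposition replaces it.

**Proposition 4.** *Every $T>0$ has a positive integer multiple $T_0$ with the following property. There are a constant $\beta$ and infinitely many primes $p$ such that*
$$\dim W(pT_0-\delta,pT_0+\delta)\le\beta$$
*for all sufficiently small $\delta>0$, depending on $p$.*

*Proof.* **Choice of $T_0$ and $p$.** Choose $T_0$ so that:

- each number $T_0/T_i$ and $T_0\lambda_j(x_i)$ is an integer or is irrational;
- $2T_0|\tau(x_i)-\tau(x_{i'})|>2\kappa+1$ whenever $\tau(x_i)\ne\tau(x_{i'})$.

Sárközy's theorem [Sa] says that a set of integers of positive upper density contains two elements differing by $p-1$, for arbitrarily large primes $p$. Cover a torus by finitely many small cubes. Apply the theorem to the set of $n$ for which $(nT_0\lambda_j(x_i))_{i,j}$ lies, modulo $1$, in a suitable cube. We obtain arbitrarily large primes for which all the numbers $(p-1)T_0\lambda_j(x_i)$ are as close to integers as we wish.

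Set
$$m_i=\sum_j\Big(\lfloor pT_0\lambda_j(x_i)\rfloor-\lfloor T_0\lambda_j(x_i)\rfloor\Big).$$
For infinitely many odd primes we then have $|m_i-(p-1)T_0\tau(x_i)|<\frac12$ for all $i$. For these primes, $m_i$ depends only on $\tau(x_i)$.

Fix such a prime. Take $\delta$ so small that $[pT_0-\delta,pT_0+\delta]$ meets $\Sigma$ at most in $pT_0$. Let $G=\mathbb Z/p$, and use $\mathbb F_p$ coefficients until the last paragraph of the proof.

Let $X_0\subset\dots\subset X_s$ be regular sublevel sets of $F_\nu$ spanning the window of Lemma 3, with one critical value at each step. Put $Y_j=X_j^G$. By Lemma 3,
$$H^*(Y_s,Y_0)=H^*(Z_{T_0+\delta/p},Z_{T_0-\delta/p}).$$
The integral cohomology of the last pair is finitely generated and independent of $p$ and $\delta$. Hence $\dim H^*(Y_s,Y_0)\le\beta_0$, with $\beta_0$ depending only on $T_0$.

**One critical circle.** A critical circle $O$ in the window corresponds to an iterate with $nT_i=pT_0$. Then $T_0/T_i$ is rational, hence an integer. So $p$ divides $n$, and $G$ fixes $O$.

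The normal bundle of the $G$-fixed manifold consists of the summands with $p\nmid l$. Each $pT_0\lambda_j(x_i)$ is irrational or divisible by $p$. By (5), the Hessian in the normal directions is therefore nondegenerate, of index $2m_i$. Over a tubular neighbourhood of $O$ in the fixed manifold, its negative bundle is a trivial bundle whose fibre is a sum of $m_i$ nontrivial complex characters of $G$. Its equivariant Euler class is a nonzero multiple of $u^{m_i}$.

Let $h(O)$ be the local cohomology of the restriction of $F_\nu$ to the fixed manifold. Apply the equivariant splitting lemma [GM, Ch] and the Thom isomorphism. They show that restriction to the fixed set maps the local $G$-equivariant cohomology of $O$ isomorphically onto
$$h(O)\otimes H^{\ge2m_i}(BG)\ \subset\ h(O)\otimes H^*(BG).\tag{6}$$

The count following (5), applied to the summands with $p\mid l$, puts $h(O)$ in degrees within $\kappa$ of $2T_0\tau(x_i)$. Call this set of degrees the $i$-th *cluster*. Clusters with different values of $\tau$ are disjoint and nonadjacent. We may therefore define $m(q)=m_i$ for $q$ in the $i$-th cluster.

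**The whole window.** For $j'<j$, put
$$\mathcal K(j,j')=\bigoplus_qH^q(Y_j,Y_{j'})\otimes H^{\ge2m(q)}(BG).$$
Only degrees $q$ in clusters occur. Coboundary maps preserve clusters, so these groups have long exact sequences for triples. Restriction followed by the linear projection defines maps
$$H_G^*(X_j,X_{j'})\to H^*(Y_j,Y_{j'})\otimes H^*(BG)\to\mathcal K(j,j')$$
that are compatible with the exact sequences. By (6), the composite is an isomorphism when $j=j'+1$. By the five lemma, it is always an isomorphism.

Thus $H_G^*(X_s,X_0)$ injects into $H^*(Y_s,Y_0)\otimes H^*(BG)$. It is therefore a free $\mathbb F_p[u]$-module of rank at most $2\beta_0$. The Gysin sequence for $u$ gives
$$\dim H^*(X_s\times_GS^1,\ X_0\times_GS^1)\le2\beta_0 .$$
Since the $G$-action extends to $S^1$, this pair is homeomorphic to $(X_s,X_0)\times(S^1/G)$. Hence $\dim H^*(X_s,X_0;\mathbb F_p)\le\beta_0$.

The same bound then holds over $\mathbb Q$. For the window cohomology $W$, the rational Gysin sequence gives $\dim W/uW\le\beta_0$. Lemma 3(iii) gives $u^NW=0$. So $\dim W\le N\beta_0$. ∎

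## 6. Rigidity

Let $C=\{1/T:T\in\Sigma\}$. This set is bounded and can accumulate only at $0$. A *cell* in $(0,\infty)^r$ is a product of connected components of $(0,\infty)\setminus C$.

**Proposition 5.** *For every $r$, if $t\le t'$ lie in the same cell, then the restriction $H^*(Z(t))\to H^*(Z(t'))$ is an isomorphism.*

*Proof.* **Step 1: a failure produces a wall.** Suppose that a nonzero class $\xi\in H^*(Z(t))$ restricts to zero on $Z(t')$. By (2), it extends to a class $\xi_0$ on $Z(t^-)$, for some $t^-<t$ in the cell. Let $D$ be the set of points $s>t^-$ in the cell, and put
$$U=\{s\in D:\xi_0|_{Z(s)}=0\}.$$

Suppose instead that all restrictions within the cell are injective, but that some $\xi\in H^*(Z(t'))$ does not extend to $Z(t)$. Choose $t^+>t'$ in the cell. Let $D$ be the set of points $s<t^+$ in the cell, and put
$$U=\{s\in D:\xi|_{Z(t^+)}\text{ extends to }Z(s)\}.$$

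In both cases $D$ is an open box, $U$ is upward closed in $D$, $t\notin U$ and $t'\in U$. Moreover, if $s\le s'$ in $D$ with $s\notin U$ and $s'\in U$, the restriction from $Z(s)$ to $Z(s')$ is not an isomorphism.

Let $\Gamma$ be the boundary of $U$ in $D$. It is nonempty. If $s<y<s'$ with $y\in\Gamma$ and $s,s'\in D$, then $s$ is interior to $D\setminus U$ and $s'$ is interior to $U$. In particular,
$$H^*(Z(s),Z(s'))\ne0.\tag{7}$$
It also follows that a ray from the origin meets $\Gamma$ at most once, and that all rays near the ray through $y$ meet $\Gamma$ near $y$. So radial projection maps $\Gamma$ homeomorphically onto an open subset of the sphere. Discard the points of $\Gamma$ that have two equal coordinates. The remaining set, still called $\Gamma$, is nonempty and has the same properties.

**Step 2: part of the wall is a hyperplane.** We claim that for each $y\in\Gamma$, some $1/T_i$ lies in the $\mathbb Q$-span of $y_1,\dots,y_r$.

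Otherwise there is a $\mathbb Q$-linear functional $\chi$ that vanishes on all the $y_j$ and satisfies $\chi(1/T_i)\notin\mathbb Z$ for all $i$. By Kronecker's theorem there is a sequence $T\to\infty$ along which
$$Ty_j\to0,\qquad T/T_i\to\chi(1/T_i)\pmod 1 .$$
For some fixed $\delta>0$, the intervals $[T-\delta,T+\delta]$ eventually miss $\Sigma$. Then $W(T-\delta,T+\delta)=0$.

Let $l$ be the integer vector nearest to $Ty$. For large $T$ its entries are positive and distinct, and
$$l/(T+\delta)<y<l/(T-\delta),$$
with both outer points in $D$. This contradicts (7) and Lemma 2, and proves the claim.

By Baire's theorem, a nonempty open subset $\Gamma_0$ of $\Gamma$ lies in a single hyperplane
$$\{y:q\cdot y=1/T_i\},\qquad q\in\mathbb Q^r .$$
Radial projection shows that $\Gamma_0$ is open in this hyperplane.

**Step 3: $q$ has at least two nonzero entries.** Otherwise the hyperplane is $\{y_j=c\}$. For every large prime $p$, the set $\Gamma_0$ contains a point $l/(p/c)$ with $l\in\mathbb N^r$ and $l_j=p$. By (7) and Lemmas 2 and 3, we have $p/c\in\Sigma$.

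Two different primes therefore give integer multiples of the same $T_{i'}$. Hence $1/c$ is an integer multiple of $T_{i'}$, and $c\in C$. This is impossible, because $\Gamma_0$ lies in a cell.

**Step 4: contradiction.** By Step 3, there is $h\in\mathbb Z^r$ with $q\cdot h=0$ and all entries nonzero. Choose $y\in\Gamma_0\cap T_i^{-1}\mathbb Q^r$ and $T>0$ with $Ty\in\mathbb Z^r$. Let $T_0$ and $\beta$ be given by Proposition 4, with $\beta$ an integer. For a large prime $p$ from that proposition, put
$$l^\alpha=pT_0y+\alpha h,\qquad \alpha=1,\dots,\beta+1 .$$
All entries of these vectors are positive and distinct, and $l^\alpha/(pT_0)\in\Gamma_0$. By (7) and Lemma 2, $\dim W(pT_0-\delta,pT_0+\delta)\ge\beta+1$ for small $\delta$. This contradicts Proposition 4. ∎

**Proof of Theorem C.** We show that its hypothesis is incompatible with (S). Put
$$\varrho(t)=\max_{x\in M}\sum_l\dim E_x^{\ge t_l}.$$
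Repeat each coordinate of $t$ exactly $n$ times, and let the circle act on the resulting set $Z$ with all weights one. If $\varrho(t)>0$, the class $u^{n\varrho(t)-1}$ is nonzero on a fibre of $Z/S^1$. The cohomology of $Z/S^1$ vanishes above degree $2n\varrho(t)-2+\dim M$. Taking $n$ large, Proposition 5 shows that $\varrho(t)=\varrho(t')$ whenever $t\le t'$ lie in one cell.

Choose $\eta>0$ such that $(\lambda_j(x_0),\lambda_j(x_0)+2\eta)$ misses $C$. Choose $x$ near $x_0$ with
$$\lambda_j(x_0)<\lambda_j(x)<\lambda_j(x_0)+\eta,\qquad \tau(x)>\tau(x_0)-\eta/2 .$$
For $T\notin\Sigma$ and $L>T(\|A\|+2\eta)$, the point $t'=(l/T)_{l\le L}$ lies in a cell, and $\varrho(t')\le T\tau(x_0)$.

Replace by $\lambda_j(x)$ every coordinate of $t'$ in $(\lambda_j(x),\lambda_j(x)+\eta]$. The resulting point $t$ lies in the same cell. Evaluating at $x$ gives
$$\varrho(t)\ge T\tau(x)-K+T\eta-1 .$$
For large $T$ this exceeds $\varrho(t')$, a contradiction. ∎

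## 7. Proof of Theorems A and B

Enlarge $C$ to a set $\{c_1>c_2>\cdots\}$ with $c_1>\|A\|$ and $c_\alpha\to0$. Proposition 5 remains true for the smaller cells. Choose numbers
$$s_0>c_1>s_1>c_2>s_2>\cdots .$$
We can make the *mesh* $\max_\alpha(s_{\alpha-1}-s_\alpha)$ as small as we wish.

### 7.1. A stratification of $M_+$

A *type* is a sequence $\mu=(\mu_1,\mu_2,\dots)$ of nonnegative integers whose sum $|\mu|$ satisfies $0<|\mu|\le K$. Its *weight* is $w(\mu)=\sum\mu_\alpha c_\alpha$.

If $\mu$ is supported in $[1,D]$, let $M_\mu^D$ be the set of $x$ such that $A_x$ has exactly $\mu_\alpha$ eigenvalues in $[s_\alpha,s_{\alpha-1})$ for each $\alpha\le D$. Define $h_D$ to be $w(\mu)$ on $M_\mu^D$ and zero outside these strata.

The function $h_D$ is a linear combination, with positive coefficients, of the upper semicontinuous functions $\dim E_x^{\ge s_\alpha}$ for $1\le\alpha\le D$. Its superlevel sets are therefore closed. Each positive level set is the topological disjoint union of its strata. The compact sets $\{h_D>0\}=\{\lambda_1\ge s_D\}$ exhaust $M_+$.

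Call $\mu$ *essential at depth $D$* if $H_c^*(M_\mu^D)\ne0$. Call it *persistent* if it is essential at all large depths. We need three facts.

**(a)** *A type essential at depth $D$ agrees in its first $D$ entries with a persistent type.* The space $M_\mu^D$ has a finite closed filtration whose successive differences are strata of depth $D+1$. One of them is essential. Repeat this step. Since $|\mu|\le K$, the type changes only finitely often.

**(b)** *A persistent type has $|\mu|\ge k$.* Its strata $M_\mu^D$ are nonempty and lie in a fixed compact subset of $M_+$. On that subset, $\lambda_k>s_D$ for large $D$.

**(c)** *Only finitely many types have a given weight, and every nonempty set of weights has a maximum.* Write types as nonincreasing $K$-tuples in $C\cup\{0\}$. Any sequence of distinct types has a subsequence along which each coordinate is constant or strictly decreasing. The weight strictly decreases along this subsequence.

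Persistent types exist by (a), since $\{h_D>0\}$ is compact and nonempty for large $D$. Let
$$\theta_1>\dots>\theta_J$$
be the $N+1$ largest weights of persistent types, or all such weights if there are fewer. By (c), there is $\eta>0$ such that each $\theta_g$ is at distance at least $\eta$ from every other persistent weight.

Call the finitely many persistent types of weight at least $\theta_J$ *leading*. Choose $d$ so large that they are supported in $[1,d]$ and are essential at all depths $D\ge d$. Fact (a) gives:

**(d)** *At any depth $D\ge d$, an essential type is either leading or has weight at most $\theta_J-\eta$. If $J\le N$, it is leading.*

Indeed, if its persistent extension is leading, the extension adds no entries. Otherwise the extension has weight at most $\theta_J-\eta$, and extending cannot decrease weight. When $J\le N$, all persistent types are leading.

### 7.2. One narrow window

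Fix $\delta_0>0$ with $2\delta_0<T_i$ for all $i$. By simultaneous approximation, there are arbitrarily large $T$ for which each $Tc_\alpha$ with $\alpha\le d$ is within $\delta_0c_d/2$ of an integer. Given such a $T$, choose $\delta\in(\delta_0/2,\delta_0)$ so that no number $(T\pm\delta)c_\alpha$ is an integer. Then $T\pm\delta\notin\Sigma$, and
$$\lfloor(T+\delta)c_\alpha\rfloor-\lfloor(T-\delta)c_\alpha\rfloor\ge1\qquad(\alpha\le d).\tag{8}$$
Put $W=W(T-\delta,T+\delta)$. Each of the $N$ simple orbits has at most one iterate in this window.

Take $L>(T+\delta)c_1$ and put $t^\pm=(l/(T\pm\delta))_{l\le L}$. Obtain $\hat t^\pm$ by replacing each coordinate by the $s_\alpha$ in the same component of $(0,\infty)\setminus C$. Both $(Z(t^+),Z(t^-))$ and $(Z(\hat t^+),Z(\hat t^-))$ include into
$$\big(Z(\min(t^+,\hat t^+)),\ Z(\min(t^-,\hat t^-))\big).$$
By Proposition 5, both inclusions are cohomology isomorphisms. Thus, as an $R$-module,
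$$W\cong H_c^*(Y),\qquad Y=\big(Z(\hat t^+)\setminus Z(\hat t^-)\big)/S^1 .$$

Choose $D\ge d$ so that all coordinates of $\hat t^\pm$ are among $s_0,\dots,s_D$. Over $M_\mu^D$, the spectral subspaces involved have constant rank and so form vector bundles. The sets $Z(\hat t^\pm)$ are there the sphere bundles of complex vector bundles $V^-\subset V^+$, of ranks
$$r^\pm=\sum_\alpha\mu_\alpha\lfloor(T\pm\delta)c_\alpha\rfloor .$$

The space $S(V^+)\setminus S(V^-)$ is equivariantly the total space of $V^-$ pulled back to $S(V^+/V^-)$. Let $Y_\mu$ be the part of $Y$ over $M_\mu^D$. The Thom isomorphism and the Leray–Hirsch theorem give
$$H_c^{*+2r^-}(Y_\mu)\cong H_c^*\big(S(V^+/V^-)/S^1\big)=\bigoplus_{j=0}^{r^+-r^--1}u^jH_c^*(M_\mu^D).\tag{9}$$
In particular, inessential types contribute nothing. The group $H_c^*(Y_\mu)$ lies in degrees within $\kappa'$ of $2Tw(\mu)$, where $\kappa'$ is independent of $T$, $D$ and $\mu$. For a leading type, (8) and (b) give $r^+-r^-\ge k$.

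Put
$$I_g=H_c^*(\{h_D=\theta_g\}),\qquad W_g=\bigoplus_{w(\mu)=\theta_g}H_c^*(Y_\mu).$$
Let $u$ act by zero on the cohomology of subsets of $M_+$. Each $I_g$ is nonzero. By (9), multiplication by $u^{k-1}$ kills no nonzero class coming from the stratum of a leading type. Therefore
$$\ell(W_g)\ge\ell(I_g)+k-1,\qquad \dim W_g\ge k\dim I_g .\tag{10}$$

Let $\Delta_g$ be the set of degrees within $\kappa'$ of $2T\theta_g$, and take $T$ so large that $2T\eta>2\kappa'+1$. By (d), strata of other weights contribute nothing in $\Delta_g$ or in the adjacent degrees. Filtering $Y$ by the superlevel sets of $h_D$ now gives module isomorphisms
$$W^{\Delta_g}\cong W_g.\tag{11}$$

### 7.3. The count

By Lemma 3(ii), for large $T$ an iterate of $\gamma_{i,\nu}$ in our window can contribute to $\Delta_g$ only if $\tau(x_i)=\theta_g$. Lemma 3(iii), (10) and (11) give
$$\#\{i:\tau(x_i)=\theta_g\}\ge\ell(I_g)+k-1 .$$
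Summing over $g$,
$$N\ge\sum_{g=1}^J\ell(I_g)+J(k-1)\ge Jk.\tag{12}$$
In particular $J\le N$. By (d), the $I_g$ account for all positive level sets of $h_D$ with nonzero compactly supported cohomology. Hence
$$\sum_g\ell(I_g)\ge\ell\big(H^*(\{h_D>0\})\big),\qquad \sum_g\dim I_g\ge\dim H^*(\{h_D>0\}).\tag{13}$$
Any finite-dimensional subspace of $H^*(M_+)$ restricts injectively to $\{h_D>0\}$, provided $d$ was chosen large enough.

**Theorem A.** Choose $d$ so that a nonzero product of length $\operatorname{CL}(M_+)$ survives this restriction. Then (12) and (13) give
$$N\ge\operatorname{CL}(M_+)+1+J(k-1)\ge\operatorname{CL}(M_+)+k .$$

**Theorem B(a).** Choose $d$ so that $\beta$ independent classes survive. The window contains at most $N$ critical circles. They are nondegenerate, so each contributes at most one to $\dim W$. By (10), (11) and (13),
$$N\ge\dim W\ge k\sum_g\dim I_g\ge k\beta .$$

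**Theorem B(b).** Here $M_+=M$. For $0\ne\xi\in H^*(M)$ and a bounded upper semicontinuous function $h$, put
$$c(\xi,h)=\sup\{\theta:\xi|_{\{h\ge\theta\}}\ne0\}.$$
This number is 1-Lipschitz in $h$ for the supremum norm. Take a nonzero product $\xi_1\cdots\xi_m$ of classes of positive degree, with $m=\operatorname{CL}(M)$. Since $\tau$ has finitely many critical points, the Lusternik–Schnirelmann theorem shows that the $m+1$ numbers $c(\xi_1\cdots\xi_j,\tau)$, $0\le j\le m$, are distinct.

If $s_d<\min\lambda_k$, then $h_D>0$ everywhere and $|h_D-\tau|$ is at most $K$ times the mesh. For a small mesh, the numbers $c(\xi_1\cdots\xi_j,h_D)$ are therefore distinct as well. Each is a value $\theta$ with $H_c^*(\{h_D=\theta\})\ne0$, so each is one of the $\theta_g$. Thus $J\ge m+1$, and (12) gives $N\ge k(\operatorname{CL}(M)+1)$.

In each case $N$ is at least the asserted bound, contrary to §4. This proves Theorems A and B. ∎

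## 8. Sharpness and genericity

In the two examples, $P=\mathbb{CP}^m\times\mathbb C^k$ and $M=\mathbb{CP}^m\times\{0\}$. Thus $\operatorname{CL}(M)=m$ and $\operatorname{SB}(M)=m+1$.

**Theorem B is sharp, even if all periods are counted.** Let $\Phi_1,\dots,\Phi_m\ge0$ be the components of the standard toric moment map on $\mathbb{CP}^m$. Choose rationally independent positive numbers $a_1,\dots,a_k,b_1,\dots,b_m$, and put
$$H=\frac{\frac12\sum a_j|z_j|^2}{1+\sum b_i\Phi_i}.$$
The level $\{H=e\}$ is also a level of $\frac12\sum a_j|z_j|^2-e\sum b_i\Phi_i$. For all but countably many $e$, this function generates a dense subgroup of $\mathbb T^{m+k}$. The periodic orbits are then the $k(m+1)$ one-dimensional torus orbits on the level, and all their iterates are nondegenerate. The function $\tau$ has $m+1$ critical points.

**Theorem A is sharp.** By Takens [Ta], a closed simply connected manifold of dimension $2n\ge6$ carries a smooth function with at most $n+1$ critical points. For $m+k\ge4$, choose $g$ on $\mathbb{CP}^m\times\mathbb{CP}^{k-1}$ with at most $m+k$ critical points. With $I=|z|^2/2$, the Hamiltonian
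$$H(x,z)=I+\exp(-1/I)\,g(x,[z])$$
is smooth and has a Morse–Bott minimum along $M$.

The quantity $I$ is conserved. The projected motion on $\mathbb{CP}^m\times\mathbb{CP}^{k-1}$ follows a vector field whose zeros are the critical points of $g$, and whose $C^1$ norm tends to zero with $I$. By [Y], the periods of its nonconstant orbits tend to infinity. Each critical point of $g$ gives one orbit on each low level. So for every fixed $T$ and all small $e$,
$$\mathcal P(e,T)\le m+k=\operatorname{CL}(M)+k .$$

**The hypothesis of Theorem C is generic.** Let $M$ be symplectic, with $\dim M>0$ and $k\ge2$. On $(TM)^\omega$, the polar decomposition writes $B$ as a complex structure times a positive Hermitian endomorphism. This endomorphism has eigenvalues $\lambda_j$ and trace $\tau$. Every small Hermitian perturbation of it arises from a small perturbation of the Hessian.

A scalar perturbation makes the maximum point $x_0$ of $\tau$ unique and nondegenerate. A traceless perturbation then makes the eigenvalues at $x_0$ simple and gives $d\lambda_1(x_0)\ne0$. These conditions are open. Hence, for an open dense set of Hessians and arbitrary higher-order terms, the number of periodic orbits on $\{H=e\}$ tends to infinity as $e\to0$.

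## References

[Ar] V. I. Arnold, First steps in symplectic topology, *Russian Math. Surveys* 41:6 (1986).

[As] V. Assenza, Magnetic curvature and existence of a closed magnetic geodesic on low energy levels, *Int. Math. Res. Not.* (2024).

[ABM] V. Assenza, G. Benedetti, L. Macarini, Periodic magnetic geodesics with every low energy: existence and localization, arXiv:2609.21931.

[BBS] G. Benedetti, J. Bimmermann, S. Sanjay, On the rigidity of Hamiltonians which are Zoll near a minimum, with an application to magnetic systems and almost-Kähler manifolds, arXiv:2604.06951.

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Ch] K.-C. Chang, *Infinite Dimensional Morse Theory and Multiple Solution Problems*, Birkhäuser, 1993, Chapter I.

[CGG] E. Çineli, V. Ginzburg, B. Gürel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

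[Gi1] V. Ginzburg, New generalizations of Poincaré's geometric theorem, *Funct. Anal. Appl.* 21 (1987).

[Gi2] V. Ginzburg, The Weinstein conjecture and the theorems of nearby and almost existence, arXiv:math/0310330.

[GG] V. Ginzburg, B. Gürel, Periodic orbits of twisted geodesic flows and the Weinstein–Moser theorem, *Comment. Math. Helv.* 84 (2009).

[GK1] V. Ginzburg, E. Kerman, Periodic orbits in magnetic fields in dimensions greater than two, arXiv:math/9902148.

[GK2] V. Ginzburg, E. Kerman, Periodic orbits of Hamiltonian flows near symplectic extrema, *Pacific J. Math.* 206 (2002).

[GL] V. Ginzburg, E. Lerman, Existence of relative periodic orbits near relative equilibria, arXiv:math/0402264.

[GM] D. Gromoll, W. Meyer, On differentiable functions with isolated critical points, *Topology* 8 (1969); Periodic geodesics on compact Riemannian manifolds, *J. Differential Geom.* 3 (1969).

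[Ke] E. Kerman, Periodic orbits of Hamiltonian flows near symplectic critical submanifolds, *Int. Math. Res. Not.* (1999), arXiv:math/9903100.

[LT] E. Lerman, T. Tokieda, On relative normal modes, arXiv:math/9901102.

[LZ] Y. Long, C. Zhu, Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$, *Ann. of Math.* 155 (2002).

[Mo] J. Moser, Periodic orbits near an equilibrium and a theorem by Alan Weinstein, *Comm. Pure Appl. Math.* 29 (1976).

[Sa] A. Sárközy, On difference sets of sequences of integers III, *Acta Math. Acad. Sci. Hungar.* 31 (1978).

[Sh] E. Shelukhin, On the Hofer–Zehnder conjecture, *Ann. of Math.* 195 (2022).

[Ta] F. Takens, The minimal number of critical points of a function on a compact manifold and the Lusternik–Schnirelman category, *Invent. Math.* 6 (1968).

[U] M. Usher, Floer homology in disk bundles and symplectically twisted geodesic flows, *J. Mod. Dyn.* 3 (2009).

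[W] A. Weinstein, Normal modes for nonlinear Hamiltonian systems, *Invent. Math.* 20 (1973).

[Y] J. Yorke, Periods of periodic solutions and the Lipschitz constant, *Proc. Amer. Math. Soc.* 22 (1969).
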